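\documentclass{amsart}
\usepackage{amsmath,amssymb,amsbsy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[thm]

\newcommand{\alg}[1]{\boldsymbol{#1}}
\newcommand{\aI}[1]{\mathbf{#1}}
\newcommand{\HSP}[1]{\mathrm{HSP}(#1)}
\newcommand{\ISP}[1]{\mathrm{ISP}(#1)}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\op}[1]{\mathsf{#1}}
\newcommand{\supp}{\op{supp}}
\newcommand{\pos}{\op{pos}}
\newcommand{\col}{\op{col}}
\newcommand{\Kbar}{\overline{\alg{K}}}
\newcommand{\Mbar}{\overline{\alg{M}}}
\newcommand{\Abar}{\overline{\alg{A}}}

\title[Undecidability of $\mathrm{HSP}=\mathrm{ISP}$]{It is undecidable whether a finitely generated quasivariety is a variety}
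\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether a finite algebra \(\alg A\) satisfies \(\HSP{\alg A}=\ISP{\alg A}\), even when the universe of \(\alg A\) is a fixed set. The proof also shows that the finite algebras whose varieties have a finite residual bound cannot be computably enumerated. The varieties involved admit only the unary and boolean types, and their solvable radicals are strongly abelian. The same construction shows that Tarski's finite basis problem remains undecidable for algebras which do satisfy \(\HSP{\alg A}=\ISP{\alg A}\).
\end{abstract}

\maketitle

Let \(\alg A\) be a finite algebra. Every member of the variety \(\HSP{\alg A}\) is a subdirect product of subdirectly irreducible algebras, so one would like to have a list of these. Their finite members can be enumerated mechanically. The difficulty is to know when the list is complete. In its simplest form the question is whether every subdirectly irreducible member of the variety embeds into \(\alg A\), that is, whether the quasivariety \(\ISP{\alg A}\) is already a variety.

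Structure theory answers this question in several large classes of varieties. One of these is the class of finitely decidable varieties, where McKenzie and Smedberg \cite{MS} obtained an explicit bound on the subdirectly irreducible algebras by proving that strongly solvable radicals are strongly abelian. In the other direction, McKenzie \cite{McK96a} proved that one cannot decide whether a finite bound exists. His theorem leaves open whether a \emph{proposed} bound can be checked, and for his algebras it can be \cite{Wil00}.

We prove that in general it cannot. The obstruction is different from McKenzie's. It does not involve the semilattice type, and it occurs in varieties whose radicals are as well behaved as the strong term condition can make them.

Section \ref{sec:Overview} collects the definitions we need, and Section \ref{sec:Results} states the three main theorems and compares them with earlier work. In Section \ref{sec:Grammars} we turn a question about context-free grammars into one about the existence of terms. Section \ref{sec:Separation} completes the construction, determines which pairs of elements can be separated by small quotients, and proves Theorem \ref{Main:radical}. Theorem \ref{Main:undecidable} is proved in Section \ref{sec:Residual}, and Theorem \ref{Main:basis} in Section \ref{sec:Basis}.

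\section{Background and preliminaries}\label{sec:Overview}

\subsection{Algebraic and logical definitions}

All languages are finite, and our general reference is \cite{BS81}. A variety is \emph{residually small} if some cardinal bounds the sizes of its subdirectly irreducible members, and \emph{residually large} otherwise. It is \emph{residually finite} if those members are all finite, and has a \emph{finite residual bound} if a natural number bounds their sizes. An algebra is \emph{finitely based} if its variety is defined by finitely many identities.

An algebra belongs to \(\ISP{\alg A}\) iff its homomorphisms into \(\alg A\) separate its elements. Hence \(\HSP{\alg A}=\ISP{\alg A}\) iff every subdirectly irreducible member of \(\HSP{\alg A}\) embeds into \(\alg A\).

\begin{fact}\label{fact:Pi1}
The set of finite algebras with \(\HSP{\alg A}=\ISP{\alg A}\) is \(\Pi^0_1\); that is, its complement is computably enumerable.
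\end{fact}

\begin{proof}
The class \(\ISP{\alg A}\) is defined by quasi-identities, and \(\HSP{\alg A}\) is locally finite. So if the two differ, they differ on a finite algebra. We can enumerate the finite members of \(\HSP{\alg A}\) and test each for membership in \(\ISP{\alg A}\).
\end{proof}

By a \emph{grammar} \(G\) we mean a context-free grammar without empty productions. It has a finite set \(T\) of terminals, a finite set \(V\) of nonterminals, a start symbol \(S\in V\), and finitely many productions \(X\to X_1\cdots X_k\), where \(k\geq 1\), \(X\in V\) and \(X_i\in T\cup V\). We call \(G\) \emph{universal} if it generates every nonempty word over \(T\). We need the classical undecidability of this property with \(T\) and \(V\) held fixed.

\begin{fact}\label{fact:grammars}
There is a computable sequence \(G_e\) (\(e<\omega\)) of grammars, all with the same \(T\), \(V\) and \(S\), such that
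\[ H=\{e : G_e\text{ is universal}\} \]
is \(\Pi^0_1\)-complete.
\end{fact}

\begin{proof}
Fix a Turing machine which accepts a \(\Sigma^0_1\)-complete set. Code its accepting computations as words over an alphabet \(T\), as in \cite[Section 8.6]{HU}. It is proved there that the words which are not accepting computations form a context-free language. Choose a grammar, with start symbol \(S'\), for the nonempty such words. An accepting computation has input \(e\) iff it begins with the word \(w_e\) consisting of the initial configuration and a separator.

Add two nonterminals \(S,U\) and the following productions, where \(\tau\) ranges over \(T\):
\begin{itemize}
\item \(S\to S'\), \(U\to\tau\) and \(U\to\tau U\);
\item \(S\to v\), for each nonempty proper prefix \(v\) of \(w_e\);
\item \(S\to v\tau\) and \(S\to v\tau U\), whenever \(v\) is a proper prefix of \(w_e\), possibly empty, and \(v\tau\) is not a prefix of \(w_e\).
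\end{itemize}
This adds to the language exactly the nonempty words which do not begin with \(w_e\). The resulting grammar is universal iff the machine does not accept \(e\).
\end{proof}

\subsection{Strongly abelian congruences and types}

A congruence \(\sigma\) is \emph{strongly abelian} if
\[ t(\vec a_1,\vec b_1)=t(\vec a_2,\vec b_2)\quad\Longrightarrow\quad t(\vec a_1,\vec b_3)=t(\vec a_2,\vec b_3) \]
for all terms \(t\) and all tuples \(\vec a_1\equiv_\sigma\vec a_2\) and \(\vec b_1\equiv_\sigma\vec b_2\equiv_\sigma\vec b_3\). Tame congruence theory \cite{HM} assigns to each cover in the congruence lattice of a finite algebra one of five types: unary (1), affine (2), boolean (3), lattice (4) or semilattice (5). A congruence is \emph{solvable} if all covers below it have type 1 or 2.

We use two basic facts from that theory, and only for Theorem \ref{Main:radical}. First, a strongly abelian atom has type 1. Second, suppose that \(\{a,b\}\) is the range of an idempotent unary polynomial, and that polynomials induce the operations of a two-element boolean algebra on it. Then every cover \(\alpha\prec\beta\) with \(\langle a,b\rangle\in\beta\setminus\alpha\) has type 3.

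\subsection{Sorted algebras}

It is convenient to build algebras with several sorts and then pass to ordinary algebras. This device is standard; for its use in decidability questions see \cite[Chapter 11]{MV} and \cite{Sme}. All sorts are required to be nonempty, in subalgebras as well.

Let \(\alg X\) have sorts \(X_1,\dots,X_r\). The ordinary algebra \(\alg X^\natural\) has universe \(X_1\times\cdots\times X_r\) and the operation
\[ d(x_1,\dots,x_r)=\langle x_1^1,\dots,x_r^r\rangle, \]
where superscripts denote components. For each basic operation \(f\colon X_{i_1}\times\cdots\times X_{i_k}\to X_j\), it also has an operation \(f^\natural(x_0,x_1,\dots,x_k)\), whose value is \(x_0\) with its \(j\)th component replaced by \(f(x_1^{i_1},\dots,x_k^{i_k})\).

\begin{lemma}\label{lemma:sorts}
Let \(\alg M\) be a finite sorted algebra. Up to isomorphism, \(\alg X\mapsto\alg X^\natural\) is a bijection of \(\HSP{\alg M}\) with \(\HSP{\alg M^\natural}\). It carries \(\ISP{\alg M}\) onto \(\ISP{\alg M^\natural}\) and preserves congruence lattices. Moreover, \(\alg M\) is finitely based iff \(\alg M^\natural\) is.
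\end{lemma}

\begin{proof}
The construction commutes with products. A nonempty relation closed under \(d\) is the product of its projections to the sorts. So the subalgebras, congruences and homomorphisms of the algebras \(\alg X^\natural\) are exactly those induced by sorted ones. This proves the assertions about \(\mathrm{HSP}\), \(\mathrm{ISP}\) and congruences.

Write \(y[i/x]\) for \(d(y,\dots,x,\dots,y)\), with \(x\) in place \(i\). The identities
\begin{gather*}
d(x,\dots,x)\approx x,\\
d\bigl(d(x_{11},\dots,x_{1r}),\dots,d(x_{r1},\dots,x_{rr})\bigr)\approx d(x_{11},\dots,x_{rr})
\end{gather*}
say that the universe is a product of \(r\) sets on which \(d\) acts as above. The identities
\[ f^\natural(x_0,x_1,\dots,x_k)\approx x_0\bigl[\,j/f^\natural(y,y[i_1/x_1],\dots,y[i_k/x_k])\bigr] \]
then say that each \(f^\natural\) comes from a sorted operation. Thus the algebras isomorphic to some \(\alg X^\natural\) form a finitely based variety. Within it, an ordinary identity is equivalent to \(r\) sorted identities, one for each component. A sorted identity of sort \(j\) is equivalent to an ordinary identity \(y[j/s]\approx y[j/t]\). So finite bases transfer in both directions.
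\end{proof}

Elements of a direct power are written in boldface, and operations are applied to them coordinatewise.

\subsection{Main results}\label{sec:Results}

It is decidable whether two finite algebras generate the same variety, and whether they generate the same quasivariety; see \cite{BeSl} for the complexity of these problems. The comparison of \(\HSP{\alg A}\) with \(\ISP{\alg A}\) is known to be decidable in the following cases.
\begin{itemize}
\item The variety is congruence modular. Freese and McKenzie \cite{FM} characterized residual smallness here, and gave an explicit finite bound when it holds.
\item The variety omits types 1 and 5. Hobby and McKenzie \cite[Chapter 10]{HM} showed that such a variety, if residually small, is congruence modular.
\item The variety is congruence meet-semidistributive. Willard \cite{Wil00} gave an algorithm which decides, from \(\alg A\) and \(m\), whether all subdirectly irreducible members have fewer than \(m\) elements.
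\item The variety is finitely decidable. The residual bound of \cite{MS} is computable from \(\alg A\).
\end{itemize}
As far as we know, the general case has remained open. The closest negative result is the following; see also \cite{McK00}.

\begin{thm}[McKenzie \cite{McK96a}]\label{thm:McKenzie}
From a Turing machine one can compute a finite algebra whose variety has a finite residual bound iff the machine halts.
\end{thm}

These algebras have a semilattice operation, so Willard's algorithm applies to them. When their varieties have a finite residual bound, a finite computation confirms it. In our first theorem the bound is known in advance, and it is the \emph{failure} of the machine to halt which makes the bound correct. Let \(H\) be the \(\Pi^0_1\)-complete set of Fact \ref{fact:grammars}.

\begin{MainThm}\label{Main:undecidable}
There is a computable sequence of algebras \(\alg A_e\) (\(e<\omega\)), all with the same finite universe, such that
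\begin{enumerate}
\item if \(e\in H\), then \(\HSP{\alg A_e}=\ISP{\alg A_e}\), and this variety is finitely based;
\item if \(e\notin H\), then \(\HSP{\alg A_e}\) is residually large.
\end{enumerate}
In particular, the problem of whether a finite algebra satisfies \(\HSP{\alg A}=\ISP{\alg A}\) is \(\Pi^0_1\)-complete, and so undecidable.
\end{MainThm}

It follows that the property of having a finite residual bound is not computably enumerable (Corollary \ref{cor:consequences}).

Finitely decidable varieties omit types 4 and 5, and by \cite{MS} the strongly solvable radicals of their finite members are strongly abelian. One might hope that these conditions suffice for an effective theory of residual smallness, as the omission of types 1 and 5 does. They do not.

\begin{MainThm}\label{Main:radical}
For every \(e\), each finite member of \(\HSP{\alg A_e}\) has only types \(1\) and \(3\), and its solvable congruences are strongly abelian. Hence residual smallness, residual finiteness, and the existence of a finite residual bound are all undecidable for finitely generated varieties with these properties.
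\end{MainThm}

The third theorem concerns identities. Park \cite{Park} conjectured that a finite algebra is finitely based whenever its variety has a finite residual bound; the question is also attributed to J\'onsson (see \cite{HJ}). This holds for congruence distributive \cite{Baker}, congruence modular \cite{McK87} and congruence meet-semidistributive \cite{Wil00} varieties, and more generally for varieties with a difference term \cite{KSW}. Tarski's finite basis problem was proved undecidable by McKenzie \cite{McK96b}, and again by Willard \cite{Wil97}, but the nonfinitely based algebras in both proofs have no finite residual bound.

\begin{MainThm}\label{Main:basis}
There is a computable sequence of algebras \(\Abar_e\) (\(e<\omega\)), all with the same finite universe, such that \(\HSP{\Abar_e}=\ISP{\Abar_e}\) for every \(e\), while \(\Abar_e\) is finitely based iff \(e\in H\).
\end{MainThm}

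Thus Park's hypothesis does not imply a finite basis, and no algorithm can tell which of the algebras satisfying it have one.

Two ideas in the construction are borrowed. From McKenzie \cite{McK96a} we take the use of an absorbing element, so that the tuples which avoid it carry out a computation, and the use of an operation which destroys large subdirectly irreducible algebras once the computation succeeds. Parsing a labelled path by Horn rules is Shmueli's method \cite{Shm} for proving the undecidability of Datalog containment. What we add is a rule which forces a term to parse every word (Section \ref{sec:Grammars}), and a variety whose residual bound depends on infinitely many such terms existing (Section \ref{sec:Separation}).

\section{From grammars to terms}\label{sec:Grammars}

Fix a grammar \(G\). We will build a finite algebra \(\alg K=\alg K(G)\) with five sorts \(E,B,P,Z,Y\). This section uses the first three, whose elements are called \emph{keys}, \emph{masks} and \emph{statements}.

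Put
\[ K_B=\{0,1\},\qquad K_E=\{0,1\}\times\{0,1,2\}. \]
The two components of a key \(u\) are its \emph{activity} \(a(u)\) and its \emph{name} \(n(u)\). No operation will take values in the sort \(E\).

Let \(C=\{0,1,2,*\}\). A \emph{record} is a triple \(s=\langle b,v,\Gamma\rangle\), where \(b\in\{0,1\}\), \(v\in C\) and \(\Gamma\subseteq C\times T\times C\). The initial record is \(s_0=\langle 0,*,\emptyset\rangle\). For a key \(u\) and a terminal \(\tau\), define
\[ s\cdot(u,\tau)=\bigl\langle\, b\vee a(u),\ n(u),\ \Gamma\cup\{\langle v,\tau,n(u)\rangle\}\,\bigr\rangle. \]
So a record describes a labelled walk which starts at \(*\) and visits names of keys. It remembers whether an active key was visited, where the walk ends, and which edges were used.

The set \(K_P\) consists of an element \(\bot\) and the formal expressions
\[ \Rec(s),\qquad \Der(s,X,p,q),\qquad \Cov(s,c), \]
where \(s\) is a record, \(X\in T\cup V\), \(p,q\in C\) and \(c\in\{0,1\}\). The \emph{goal} is the statement
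\[ \gamma=\Cov(s_0,1). \]

There are two operations into \(P\) which take a mask as an argument:
\[ \op{init}(1)=\Rec(s_0),\quad \op{init}(0)=\bot;\qquad p|1=p,\quad p|0=\bot\quad(p\in K_P). \]
The remaining operations into \(P\) are the \emph{rules} below. In each, \(s=\langle b,v,\Gamma\rangle\) is any record and \(u,u'\) are any keys. \emph{A rule takes the value \(\bot\) on all arguments not of the displayed form.}
\begin{enumerate}
\item[(R1)] For each \(\tau\in T\):
\[ \Rec(s),\ u\ \longmapsto\ \Rec(s\cdot(u,\tau)). \]
\item[(R2)] For each \(\tau\in T\), two rules:
\begin{align*}
\Rec(s),\ u'&\ \longmapsto\ \Der(s,\tau,*,n(u')) &&\text{if }\langle *,\tau,n(u')\rangle\in\Gamma,\\
\Rec(s),\ u,\ u'&\ \longmapsto\ \Der(s,\tau,n(u),n(u')) &&\text{if }\langle n(u),\tau,n(u')\rangle\in\Gamma.
\end{align*}
\item[(R3)] For each production \(X\to X_1\cdots X_k\):
\[ \Der(s,X_1,p_0,p_1),\ \dots,\ \Der(s,X_k,p_{k-1},p_k)\ \longmapsto\ \Der(s,X,p_0,p_k). \]
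\item[(R4)] \(\Rec(s)\longmapsto\Cov(s,b)\).
\item[(R5)] One rule with \(2+2|T|\) arguments. Its value is \(\Cov(s,c\vee a(u))\) when its arguments are \(\Cov(s,c)\), the key \(u\), and the statements
\[ \Cov(s\cdot(u,\tau),1),\qquad \Der(s\cdot(u,\tau),S,*,n(u))\qquad(\tau\in T). \]
\end{enumerate}

Rule (R5) is the important one. It allows the activity of \(u\) to be counted only after the walk has been extended to \(u\), with every possible label, and each extension has been parsed and carried to its conclusion. A term which has to count many keys is therefore forced to parse all long words.

\begin{lemma}\label{lemma:complete}
Suppose that \(G\) is universal. For each \(N\geq1\) there is a term \(t_N(\xi,u_1,\dots,u_N)\) of sort \(P\) which takes the value \(\gamma\) in \(\alg K\) whenever \(\xi=1\) and some \(a(u_j)=1\).
\end{lemma}

\begin{proof}
A \emph{history} is a sequence \(h=(j_1,\tau_1)\cdots(j_m,\tau_m)\), where \(m\geq 0\), the \(j_i\) are distinct members of \(\{1,\dots,N\}\), and \(\tau_i\in T\). We build terms for each history and compute their values under an arbitrary assignment as in the statement. The terms will not depend on the assignment. Put
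\[ s_h=s_0\cdot(u_{j_1},\tau_1)\cdots(u_{j_m},\tau_m). \]

From \(\op{init}(\xi)\) and (R1) we obtain a term \(R_h\) with value \(\Rec(s_h)\). If \(m\geq1\), applying (R2) to \(R_h\) gives terms with values
\[ \Der(s_h,\tau_1,*,n(u_{j_1})),\qquad \Der(s_h,\tau_i,n(u_{j_{i-1}}),n(u_{j_i}))\quad(1<i\leq m). \]
Choose a derivation tree for \(\tau_1\cdots\tau_m\), and combine these terms along it by (R3). This gives a term \(D_h\) with value \(\Der(s_h,S,*,n(u_{j_m}))\).

We now construct a term \(C_h\) with value \(\Cov(s_h,1)\), by downward induction on \(m\). Applying (R4) to \(R_h\) gives the value
\[ \Cov\bigl(s_h,\ a(u_{j_1})\vee\cdots\vee a(u_{j_m})\bigr). \]
For each \(j\) not occurring in \(h\), in turn, apply (R5) to the term built so far, the variable \(u_j\), and the terms \(C_{h(j,\tau)}\) and \(D_{h(j,\tau)}\) for \(\tau\in T\). When \(m=N\) there is no such \(j\), which starts the induction. The final value is \(\Cov(s_h,a(u_1)\vee\cdots\vee a(u_N))=\Cov(s_h,1)\).

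Take for \(t_N\) the term \(C_h\) of the empty history.
\end{proof}

For the converse we use a particular family of keys in a power of \(\alg K\). Given \(N\geq1\) and a nonempty set \(J\), let
\[ I=\{1,\dots,N\}\times\{0,1,2\}^N\times J. \]
The coordinates with first entry \(i\) form the \emph{\(i\)th block} of \(I\). For \(1\leq j\leq N\), let \(\aI u_j\in K_E^I\) have name \(f_j\) at the coordinate \(\langle i,f,x\rangle\), and let it be active there iff \(i=j\). Let \(D_P\subseteq K_P^I\) be the set of all tuples generated by \(\op{init}\), \(|\) and the rules, using the keys \(\aI u_1,\dots,\aI u_N\) and all masks in \(\{0,1\}^I\).

\begin{lemma}\label{lemma:sound}
Suppose that \(G\) fails to generate the word \(\tau_1\cdots\tau_M\), where \(1\leq M\leq N\). Then the constant tuple with value \(\gamma\) does not belong to \(D_P\).
\end{lemma}

\begin{proof}
Let \(F\) be the set of those members of \(D_P\) which have no coordinate equal to \(\bot\). Each rule returns \(\bot\) if one of its arguments is \(\bot\). The operations \(\op{init}\) and \(|\) produce a member of \(F\) only when the mask is constantly \(1\). So every member of \(F\) is obtained from the constant tuple \(\Rec(s_0)\) by applying rules, with all intermediate results in \(F\). Both claims below are proved by induction on the length of such a construction.

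Each member of \(F\) has the same form at all coordinates, so it can be written as \(\Rec(\aI s)\), \(\Der(\aI s,X,\aI p,\aI q)\) or \(\Cov(\aI s,\aI c)\). Let \(\aI v_0\) be constantly \(*\), and let \(\aI v_j=n(\aI u_j)\) for \(1\leq j\leq N\). These \(N+1\) tuples are distinct. For \(0\leq m\leq M\), put
\[ \aI s_m=s_0\cdot(\aI u_1,\tau_1)\cdots(\aI u_m,\tau_m). \]

\begin{claim}\label{claim:parse}
If \(\Der(\aI s_m,X,\aI p,\aI q)\in F\), then \(\aI p=\aI v_k\) and \(\aI q=\aI v_l\) for some \(0\leq k<l\leq m\), and \(X\) derives the word \(\tau_{k+1}\cdots\tau_l\).
\end{claim}

Suppose that the last rule applied is (R2). Then \(\aI p=\aI v_k\) and \(\aI q=\aI v_l\) for some \(0\leq k\leq N\) and \(1\leq l\leq N\). At each coordinate, the triple \(\langle\aI v_k,X,\aI v_l\rangle\) agrees with one of the triples \(\langle\aI v_{i-1},\tau_i,\aI v_i\rangle\), \(1\leq i\leq m\). Choose a coordinate with \(f_l=1\), with \(f_k=2\) if \(k\notin\{0,l\}\), and with all other entries of \(f\) equal to \(0\). There the value of \(\aI v_k\) is shared by no other \(\aI v_j\), and the same is true of \(\aI v_l\). Hence \(k=i-1\), \(l=i\) and \(X=\tau_i\) for some \(i\leq m\).

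Otherwise the last rule is (R3), and the inductive hypothesis applies to each of its arguments. Since the \(\aI v_j\) are distinct, the corresponding segments of \(\tau_1\cdots\tau_m\) are consecutive, and \(X\) derives their concatenation. This proves the claim.

\begin{claim}\label{claim:branch}
Let \(m<M\). Suppose that \(\Cov(\aI s_m,\aI c)\in F\), and that \(\aI c\) takes the value \(1\) somewhere in block \(m+1\). Then
\[ \Cov(\aI s_{m+1},\aI 1)\in F\qquad\text{and}\qquad\Der(\aI s_{m+1},S,\aI v_0,\aI v_{m+1})\in F. \]
\end{claim}

The last rule cannot be (R4), since \(a(\aI u_1)\vee\cdots\vee a(\aI u_m)\) vanishes on block \(m+1\). So it is (R5), applied with some key \(\aI u_j\). If \(j=m+1\), the two required tuples are among its arguments. If \(j\neq m+1\), then \(a(\aI u_j)\) vanishes on block \(m+1\). The first argument of the rule then satisfies the hypothesis of the claim, and we are done by induction.

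Now suppose that the constant tuple \(\gamma\), which is \(\Cov(\aI s_0,\aI 1)\), belongs to \(D_P\). It then belongs to \(F\). Applying Claim \ref{claim:branch} \(M\) times gives \(\Der(\aI s_M,S,\aI v_0,\aI v_M)\in F\). By Claim \ref{claim:parse}, \(G\) generates \(\tau_1\cdots\tau_M\), contrary to hypothesis.
\end{proof}

\section{Separating points by small quotients}\label{sec:Separation}

We now add the sorts \(Z\) and \(Y\), whose elements are called \emph{colours} and \emph{tokens}:
\[ K_Z=\{0,1\},\qquad K_Y=\{o\}\cup(\{0,1\}\times\{0,1\}). \]
The token \(\langle i,j\rangle\) has \emph{position} \(i\) and \emph{colour} \(j\). The \emph{zero} elements of the sorts \(E,B,P,Z,Y\) are \(\langle0,0\rangle,0,\bot,0,o\), respectively. The remaining operations of \(\alg K\) are as follows.
\begin{itemize}
\item Each of \(B\) and \(Z\) has the operations \(+,\cdot,0\) of the two-element ring. There is no constant \(1\). The operation \(\iota\colon B\to Z\) is the identity map of \(\{0,1\}\).
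\item For each nonzero element \(c\) of \(K_E\) or \(K_P\), there is a unary \emph{test} \(x\mapsto[x=c]\) from that sort into \(B\), with value \(1\) iff \(x=c\).
\item The operations \(\supp,\pos\colon Y\to B\) and \(\col\colon Y\to Z\) vanish at \(o\), and
\[ \supp\langle i,j\rangle=1,\qquad\pos\langle i,j\rangle=i,\qquad\col\langle i,j\rangle=j. \]
\item The operations \(\ell,r\colon B\to Y\) are given by
\[ \ell(0)=r(0)=o,\qquad\ell(1)=\langle0,0\rangle,\qquad r(1)=\langle1,1\rangle. \]
\item An operation \(Y\times E\times B\to Y\), written \(m_{u,\xi}(y)\), is given by
\[ m_{u,\xi}(o)=o,\qquad m_{u,\xi}\langle i,j\rangle=\langle i+a(u)\xi,\ j\rangle. \]
\item The operation \(\op{put}\colon P\times B\times Z\to Y\) is given by
\[ \op{put}(\gamma,\xi,z)=\langle\xi,z\rangle,\qquad\op{put}(p,\xi,z)=o\quad(p\neq\gamma). \]
\end{itemize}
Observe that \(a(u)\) is a sum of three tests, and hence a term of sort \(B\). In a boolean ring we write \(\xi\leq\eta\) for \(\xi\eta=\xi\), and \(\xi\vee\eta\) for \(\xi+\eta+\xi\eta\).

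Here is the purpose of these operations. In a power of \(\alg K\), the tokens \(\ell(\xi)\) and \(r(\xi)\) start at opposite positions. They can be brought to the same position exactly when finitely many of the available keys cover \(\xi\) by their activities. In that case there is a danger of a large subdirectly irreducible quotient. The operation \(\op{put}\) removes the danger, provided that the goal can be derived on all of \(\xi\).

Collapsing \(K_Z\) and forgetting the colours of tokens defines a congruence of \(\alg K\); call the quotient \(\Kbar\). We need two more small algebras. The algebra \(\alg 2_E\) has two keys, and its other sorts are singletons. The algebra \(\alg 2_Y\) has two tokens \(o,o'\), and its other sorts are singletons; in it, \(m_{u,\xi}\) is the identity and \(\ell,r,\op{put}\) are constantly \(o\). Define
\[ \alg M(G)=\alg K\times\Kbar\times\alg 2_E\times\alg 2_Y,\qquad\Mbar(G)=\Kbar\times\alg 2_E\times\alg 2_Y, \]
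and
\[ \alg A_e=\alg M(G_e)^\natural,\qquad\Abar_e=\Mbar(G_e)^\natural. \]
These algebras are computable from \(e\). Their universes depend only on \(T\) and \(V\), and so not on \(e\).

Each of the four factors has a subalgebra in which every sort is a singleton; in \(\alg K\) it consists of the zeros. So each factor of \(\alg M\) embeds into \(\alg M\). Hence an algebra belongs to \(\ISP{\alg M}\) iff homomorphisms into the factors separate the elements of each sort. The same holds for \(\Mbar\).

\begin{defn}
The \emph{readings} of a key or a statement are the values of the tests on it. The readings of a token \(y\) are \(\supp(y)\), \(\pos(y)\) and \(\col(y)\). A mask or a colour is its own only reading.
\end{defn}

An element of a given sort of \(\alg K\) is determined by its readings, and an element of \(\Kbar\) by its readings of sort \(B\).

Let \(f\) be a basic operation into \(P\) or \(Y\). In \(\alg K\), each reading of \(f(\vec x)\) of sort \(B\) is a function of the readings of \(\vec x\) of sort \(B\), and vanishes when they all do. It is therefore a ring polynomial in those readings, without constant term. Likewise, if \(f\) takes values in \(Y\), then \(\col(f(\vec x))\) is such a polynomial in the readings of \(\vec x\) of sort \(Z\) and the \(\iota\)-images of those of sort \(B\). Fix one polynomial for each \(f\) and each reading.

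\begin{defn}
Let \(\Delta\) be the following finite set of identities.
\begin{enumerate}
\item[(\(\Delta\)1)] The sorts \(B\) and \(Z\) are boolean rings, \(\iota\) is a ring homomorphism, \([x=c][x=c']\approx0\) for \(c\neq c'\), and
\[ \pos(y)\leq\supp(y),\qquad\col(y)\leq\iota(\supp(y)). \]
\item[(\(\Delta\)2)] The readings of each \(f(\vec x)\) are given by the polynomials just fixed.
\item[(\(\Delta\)3)] With \(\varepsilon(p,q)=\sum_{c\neq\bot}[p=c][q=c]\),
\[ p|\varepsilon(p,p)\approx p,\qquad p|\varepsilon(p,q)\approx q|\varepsilon(p,q). \]
\item[(\(\Delta\)4)] The maps \(m_{u,\xi}\) commute with one another, and
\begin{align*}
m_{u,0}(y)&\approx y, & m_{u,\xi}(m_{u,\eta}(y))&\approx m_{u,\xi+\eta}(y),\\
m_{u,\xi}(y)&\approx m_{u,\,\xi a(u)\supp(y)}(y), & m_{u,\,\xi a(u)a(u')}(y)&\approx m_{u',\,\xi a(u)a(u')}(y).
\end{align*}
\item[(\(\Delta\)5)] With \(g=[p=\gamma]\),
\begin{gather*}
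\ell(g)\approx\op{put}(p,0,0),\qquad r(g)\approx\op{put}(p,g,\iota(g)),\\
m_{u,\eta}(\op{put}(p,\xi,z))\approx\op{put}(p,\ \xi+a(u)\eta,\ z),\\
\op{put}(p,\xi,z)\approx\op{put}(p|g,\ \xi g,\ z\iota(g)).
\end{gather*}
\end{enumerate}
\end{defn}

These identities hold in \(\alg K\) by inspection, and so in \(\Kbar\). They hold in \(\alg 2_E\), since none has sort \(E\). In \(\alg 2_Y\), both sides of each identity in (\(\Delta\)4) equal \(y\), and both sides of each in (\(\Delta\)5) equal \(o\). So \(\Delta\) holds in \(\alg M\) and in \(\Mbar\).

For the next three lemmas, let \(\alg X\) be any model of \(\Delta\), finite or infinite.

\begin{lemma}\label{lemma:readings}
\begin{enumerate}
\item Two elements of \(\alg X\) which differ in a reading of sort \(B\) are separated by a homomorphism into \(\Kbar\). Two which differ in a reading of sort \(Z\) are separated by a homomorphism into \(\alg K\).
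\item Every identity of sort \(B\) or \(Z\) which holds in \(\alg K\) holds in \(\alg X\).
\item Statements of \(\alg X\) with the same readings are equal.
\item Tokens in the range of \(\op{put}\) with the same readings are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let \(\zeta\colon X_Z\to\{0,1\}\) be a ring homomorphism, and put \(\beta=\zeta\circ\iota\). Define \(h\colon\alg X\to\alg K\) to be \(\beta\) on masks and \(\zeta\) on colours. Send a key or statement \(x\) to the nonzero \(c\) with \(\beta([x=c])=1\), or to zero if there is none. Send a token \(y\) to \(o\) if \(\beta(\supp(y))=0\), and to \(\langle\beta(\pos(y)),\zeta(\col(y))\rangle\) otherwise.

By (\(\Delta\)1), \(h\) is well defined and commutes with the ring operations, with \(\iota\), and with all readings. For any other basic operation \(f\), (\(\Delta\)2) shows that \(h(f(\vec x))\) and \(f(h(\vec x))\) have the same readings, so they are equal. Thus \(h\) is a homomorphism.

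In the same way, omitting colours, every ring homomorphism \(\beta\colon X_B\to\{0,1\}\) extends to a homomorphism \(\alg X\to\Kbar\). Since homomorphisms into \(\{0,1\}\) separate the elements of a boolean ring, (1) follows.

(2) This follows from (1), because \(\Kbar\) is a quotient of \(\alg K\).

(3) If \(p\) and \(q\) have the same readings, then \(\varepsilon(p,p)=\varepsilon(p,q)=\varepsilon(q,q)\). Now apply (\(\Delta\)3).

(4) Let \(g=[p=\gamma]\). By (2), the readings of \(\op{put}(p,\xi,z)\) are \(g\), \(\xi g\) and \(z\iota(g)\). The test for \(\gamma\) takes the value \(g\) on \(p|g\), and all other tests vanish on it. So by (3), \(p|g\) is determined by \(g\). The last identity of (\(\Delta\)5) now shows that the token is determined by its readings.
\end{proof}

Call the maps \(m_{u,\xi}\) on \(X_Y\) \emph{moves}. By (\(\Delta\)4) they are commuting involutions. An \emph{orbit} will mean an orbit of the group which they generate. By Lemma \ref{lemma:readings}(2), moves preserve \(\supp\) and \(\col\), and
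\begin{equation}\label{eq:pos}
\pos(m_{u,\xi}(y))=\pos(y)+\xi\,a(u)\,\supp(y).
\end{equation}

\begin{lemma}\label{lemma:orbits}
Two tokens in the same orbit with the same value of \(\pos\) are equal.
\end{lemma}

\begin{proof}
Let \(y'=m_{u_k,\xi_k}\cdots m_{u_1,\xi_1}(y)\) and \(\pos(y')=\pos(y)\). By (\(\Delta\)4) we may assume that \(\xi_i\leq a(u_i)\supp(y)\) for all \(i\). Then \(\sum_i\xi_i=0\), by \eqref{eq:pos}.

The \(\xi_i\) generate a finite boolean ring. Split each \(m_{u_i,\xi_i}\) into the moves \(m_{u_i,\eta}\), where \(\eta\) runs over the atoms of this ring below \(\xi_i\). Each atom occurs an even number of times in all. If \(\eta\) lies below both \(\xi_i\) and \(\xi_j\), then \(\eta=\eta\,a(u_i)a(u_j)\), and so \(m_{u_i,\eta}=m_{u_j,\eta}\). Hence the moves cancel in pairs, and \(y'=y\).
\end{proof}

\begin{defn}
A mask \(\xi\in X_B\) is \emph{covered} if \(\xi\leq a(u_1)\vee\cdots\vee a(u_N)\) for some keys \(u_1,\dots,u_N\in X_E\). It is \emph{certified} if \(\xi=[p=\gamma]\) for some \(p\in X_P\).
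\end{defn}

The next lemma identifies the only way in which a model of \(\Delta\) can fail to lie in \(\ISP{\alg M}\).

\begin{lemma}\label{lemma:separation}
Let \(y\neq y'\) be elements of the same sort of \(\alg X\). Suppose either that no homomorphism into \(\alg M\) separates them, or that \(X_Z\) is a singleton and no homomorphism into \(\Mbar\) separates them. Then
\begin{enumerate}
\item \(y\) and \(y'\) are tokens with the same readings;
\item with \(\xi=\supp(y)\), one of them lies in the orbit of \(\ell(\xi)\) and the other in the orbit of \(r(\xi)\);
\item \(\xi\) is covered but not certified.
\end{enumerate}
\end{lemma}

\begin{proof}
Under either hypothesis, Lemma \ref{lemma:readings}(1) shows that \(y\) and \(y'\) have the same readings. So they are not masks or colours, and by Lemma \ref{lemma:readings}(3) they are not statements. Every map from \(X_E\) to a two-element set extends to a homomorphism into \(\alg 2_E\), so they are not keys. This proves (1). By Lemma \ref{lemma:orbits}, they lie in different orbits.

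Suppose that an orbit meets none of the ranges of \(\ell\), \(r\) and \(\op{put}\). Sending its members to \(o'\) and all other tokens to \(o\) then defines a homomorphism into \(\alg 2_Y\). It follows that the orbits of \(y\) and \(y'\) each meet one of these ranges. The range of \(\op{put}\) is closed under moves by (\(\Delta\)5), and \(\supp(\ell(\eta))=\supp(r(\eta))=\eta\). So each of \(y,y'\) lies in the range of \(\op{put}\), in the orbit of \(\ell(\xi)\), or in the orbit of \(r(\xi)\).

If \(\xi\) were certified, (\(\Delta\)5) would place both of these orbits inside the range of \(\op{put}\), and Lemma \ref{lemma:readings}(4) would give \(y=y'\). So \(\xi\) is not certified. Since \(\supp(\op{put}(p,\eta,z))=[p=\gamma]\), neither token is in the range of \(\op{put}\). This proves (2).

Finally, \(\pos(\ell(\xi))=0\) and \(\pos(r(\xi))=\xi\). By \eqref{eq:pos}, the equation \(\pos(y)=\pos(y')\) expresses \(\xi\) as a finite sum of masks, each lying below the activity of some key. So \(\xi\) is covered.
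\end{proof}

The same identities determine the solvable radical.

\begin{proof}[Proof of Theorem \ref{Main:radical}]
Let \(\alg X\) be a finite model of \(\Delta\). Let \(\sigma\) relate two elements of the same sort when they have the same readings. By (\(\Delta\)2) this is a congruence, and it is the equality relation on the sorts \(B\), \(Z\) and \(P\).

We claim that every term, restricted to a product of \(\sigma\)-classes, depends on at most one variable. A term of sort \(B\), \(Z\) or \(P\) is constant there, and a term of sort \(E\) is a variable. A term of sort \(Y\) consists of a sequence of moves, applied either to a variable or to a value of \(\ell\), \(r\) or \(\op{put}\). Such a value is constant on the product. By the last two identities of (\(\Delta\)4), \(m_{u,\xi}=m_{u',\xi}\) whenever \(a(u)=a(u')\), so the moves do not vary either. This proves the claim.

Consequently each component of a term of \(\alg X^\natural\) depends on at most one variable on each product of \(\sigma\)-classes. A function of at most one variable satisfies the strong term condition, so \(\sigma\) is strongly abelian in \(\alg X^\natural\).

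Now let \(\alpha\) be a congruence not below \(\sigma\). Then \(\alpha\) is nontrivial on \(X_B\) or on \(X_Z\), so it relates \(0\) to an atom \(b\) of that boolean ring. Multiplying this component by \(b\), and making the other components constant, is an idempotent polynomial of \(\alg X^\natural\). Its range consists of two \(\alpha\)-related elements and carries the operations of a boolean algebra. So there is a cover of type 3 below \(\alpha\), and \(\alpha\) is not solvable.

Thus every solvable congruence lies below \(\sigma\) and is strongly abelian, and every atom has type 1 or 3. Applying this to the quotients of \(\alg X\) shows that every cover has type 1 or 3. By Lemma \ref{lemma:sorts}, this proves the first assertion of the theorem. The second follows from the first and Theorem \ref{Main:undecidable}, which we prove next.
\end{proof}

\section{The residual bound holds exactly for universal grammars}\label{sec:Residual}

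\begin{lemma}\label{lemma:positive}
If \(G\) is universal, then every model of \(\Delta\) belongs to \(\ISP{\alg M}\), and every model of \(\Delta\) with only one colour belongs to \(\ISP{\Mbar}\).
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:separation}, it is enough to show that in a model \(\alg X\) of \(\Delta\) every covered mask is certified. Let \(t_N\) be the term of Lemma \ref{lemma:complete}. Then \(\alg K\) satisfies
\[ \xi\cdot\bigl(a(u_1)\vee\cdots\vee a(u_N)\bigr)\ \leq\ [\,t_N(\xi,u_1,\dots,u_N)=\gamma\,]. \]
This is an identity of sort \(B\), so it holds in \(\alg X\) by Lemma \ref{lemma:readings}(2). Hence for each covered \(\xi\in X_B\) there is \(p\in X_P\) with \(\xi\leq[p=\gamma]\). Then
\[ [\,(p|\xi)=\gamma\,]=\xi\cdot[p=\gamma]=\xi, \]
so \(\xi\) is certified.
\end{proof}

The algebras in the next lemma will be used for both of the remaining theorems.

\begin{lemma}\label{lemma:negative}
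Suppose that \(G\) fails to generate some word of length \(M\geq1\). Let \(N\geq\max(M,2)\), and let \(J\) be a nonempty set. There is an algebra \(\alg X\in\HSP{\alg K}\) with exactly \(N\) keys and more than \(2^{|J|}\) masks, such that
\begin{enumerate}
\item two distinct tokens of \(\alg X\) are identified by every congruence which is nontrivial on \(X_B\);
\item deleting any one key from \(\alg X\) leaves a subalgebra which belongs to \(\ISP{\Mbar}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Take \(I\), the keys \(\aI u_j\) and the set \(D_P\) as in Lemma \ref{lemma:sound}. Put
\[ D_E=\{\aI u_1,\dots,\aI u_N\},\qquad D_B=D_Z=\{0,1\}^I. \]
Call a tuple \(\aI y\in K_Y^I\) \emph{partial} if \(\supp(\aI y)\neq\aI 1\). Let \(D_Y\) consist of all partial tuples, together with all tuples on which \(\col\) is constant.

By Lemma \ref{lemma:sound}, the tuple \(\op{put}(\aI p,\boldsymbol\xi,\aI z)\) is partial whenever \(\aI p\in D_P\). The values of \(\ell\) and \(r\) lie in \(D_Y\), and moves preserve \(\supp\) and \(\col\). So these five sets form a subalgebra \(\alg D\leq\alg K^I\).

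Let \(\Theta\) be equality on the sorts \(E\), \(B\) and \(P\), and the total relation on \(Z\). On \(Y\), let it relate two distinct tuples iff both are partial and they have the same \(\supp\) and the same \(\pos\).

\begin{claim}
\(\Theta\) is a congruence of \(\alg D\).
\end{claim}

We need only consider operations which have an argument of sort \(Y\) or \(Z\), and whose values are not of sort \(Z\). The operations \(\supp\) and \(\pos\) respect \(\Theta\) by definition, and moves do so by \eqref{eq:pos}. The values of \(\op{put}\) are partial, and changing its last argument changes neither \(\supp\) nor \(\pos\). This proves the claim.

Let \(\alg X=\alg D/\Theta\). Since \(|I|\geq 2|J|\), it has at least \(2^{|J|}\) masks, and strictly more if \(J\) is finite. If \(J\) is infinite, we obtain strictly more by first replacing \(J\) with its power set.

For (1), let \(g=m_{\aI u_1,\aI 1}\cdots m_{\aI u_N,\aI 1}\). Exactly one key is active at each coordinate, so \(g\) changes the position at every coordinate other than those with value \(o\). Thus \(g(\ell(\aI 1))\) is constantly \(\langle1,0\rangle\), while \(r(\aI 1)\) is constantly \(\langle1,1\rangle\). These tuples are not partial, so they remain distinct in \(\alg X\). On the other hand,
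\[ g(\ell(\boldsymbol\xi))\equiv_\Theta r(\boldsymbol\xi)\qquad\text{for every }\boldsymbol\xi\neq\aI 1. \]
Let \(\alpha\) be a congruence of \(\alg X\) which relates distinct masks \(\boldsymbol\eta\) and \(\boldsymbol\eta'\). It relates \(\aI 1\) to \(\boldsymbol\xi=\aI 1+\boldsymbol\eta+\boldsymbol\eta'\neq\aI 1\). In \(\alg X\) we then have
\[ g(\ell(\aI 1))\equiv_\alpha g(\ell(\boldsymbol\xi))=r(\boldsymbol\xi)\equiv_\alpha r(\aI 1), \]
which proves (1).

For (2), delete \(\aI u_j\) from the sort \(E\). Since no operation takes values in \(E\), what remains is a subalgebra \(\alg X_j\). It satisfies \(\Delta\) and has only one colour. Suppose that two distinct elements of \(\alg X_j\) are separated by no homomorphism into \(\Mbar\). By Lemma \ref{lemma:separation}, they are tokens with the same readings, and their support is covered in \(\alg X_j\). That support vanishes on block \(j\), so both tokens are partial. They are then equal by the definition of \(\Theta\), a contradiction.
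\end{proof}

\begin{proof}[Proof of Theorem \ref{Main:undecidable}]
By Lemma \ref{lemma:sorts} we may work with \(\alg M=\alg M(G_e)\). If \(e\in H\), Lemma \ref{lemma:positive} gives
\[ \ISP{\alg M}\subseteq\HSP{\alg M}\subseteq\mathrm{Mod}(\Delta)\subseteq\ISP{\alg M}, \]
which proves (1).

If \(e\notin H\), take \(\alg X\) from Lemma \ref{lemma:negative}. Choose a congruence \(\alpha\) maximal among those which separate the two tokens in part (1) of that lemma. Then \(\alg X/\alpha\) is a subdirectly irreducible member of \(\HSP{\alg M}\). Since \(\alpha\) is trivial on \(X_B\), this algebra has more than \(2^{|J|}\) masks. As \(J\) is arbitrary, (2) follows.

Thus \(e\in H\) iff \(\HSP{\alg A_e}=\ISP{\alg A_e}\). Together with Facts \ref{fact:Pi1} and \ref{fact:grammars}, this gives \(\Pi^0_1\)-completeness.
\end{proof}

\begin{cor}\label{cor:consequences}
\begin{enumerate}
\item Neither the set of finite algebras whose varieties have a finite residual bound, nor its complement, is computably enumerable.
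\item There is an integer \(n\) with the following property. For every \(m<\omega\), some \(n\)-element algebra \(\alg A\) generates a residually large variety in which every subdirectly irreducible algebra with at most \(m\) elements embeds into \(\alg A\).
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) combines Theorems \ref{Main:undecidable} and \ref{thm:McKenzie}.

For (2), let \(n\) be the common size of the algebras \(\alg A_e\), and suppose that the assertion fails for some \(m\). Then \(e\notin H\) iff \(\HSP{\alg A_e}\) contains a subdirectly irreducible algebra with at most \(m\) elements which does not embed into \(\alg A_e\). This can be decided by inspecting the quotients of the free algebra on \(m\) generators, which is finite and computable from \(\alg A_e\). But \(H\) is not computable.
\end{proof}

\section{The finite basis problem under a finite residual bound}\label{sec:Basis}

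Forgetting colours makes new identities true. These restore the residual bound whether or not the grammar is universal.

\begin{lemma}\label{lemma:always}
For every grammar \(G\), \(\HSP{\Mbar}=\ISP{\Mbar}\).
\end{lemma}

\begin{proof}
For \(k\geq0\), write \(\pi=\sum_{i=1}^k a(u_i)\eta_i\). Then \(\Mbar\) satisfies
\begin{equation}\label{eq:long}
m_{u_k,\eta_k}\cdots m_{u_1,\eta_1}\bigl(\ell(\xi\pi)\bigr)\approx r(\xi\pi).
\end{equation}
Indeed, in \(\Kbar\) both sides equal \(o\) if \(\xi\pi=0\), and both equal the unique token with position \(1\) if \(\xi\pi=1\). In \(\alg 2_Y\) both sides equal \(o\), and \(\alg 2_E\) has only one token.

Let \(\alg X\in\HSP{\Mbar}\). It satisfies \(\Delta\) and has only one colour. If it is not in \(\ISP{\Mbar}\), Lemma \ref{lemma:separation} provides distinct tokens with the same readings, lying in the orbits of \(\ell(\xi)\) and \(r(\xi)\). Applying the same moves to both, we may assume that they are
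\[ y=m_{u_k,\eta_k}\cdots m_{u_1,\eta_1}(\ell(\xi))\qquad\text{and}\qquad y'=r(\xi). \]
By \eqref{eq:pos}, the equation \(\pos(y)=\pos(y')\) says that \(\xi\pi=\xi\). Now \eqref{eq:long} gives \(y=y'\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main:basis}]
By Lemma \ref{lemma:sorts} we may work with \(\Mbar=\Mbar(G_e)\). Lemma \ref{lemma:always} gives \(\HSP{\Mbar}=\ISP{\Mbar}\).

If \(e\in H\), then by Lemma \ref{lemma:positive} this variety is defined by \(\Delta\) together with the identity \(z\approx0\) of sort \(Z\).

Let \(e\notin H\), and let \(\Phi\) be any finite set of identities true in \(\Mbar\). Take \(\alg X\) from Lemma \ref{lemma:negative}, with \(J\) a singleton and with \(N\) larger than the number of variables in any member of \(\Phi\). An assignment in \(\alg X\) of the variables of such an identity omits some key. By part (2) of the lemma, it takes its values in a subalgebra belonging to \(\ISP{\Mbar}\). Hence \(\alg X\) satisfies \(\Phi\).

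However, \(\Mbar\) has only two masks, and \(\alg X\) has more. By part (1) of the lemma, two distinct tokens are identified by every homomorphism \(\alg X\to\Mbar\). Therefore \(\alg X\notin\ISP{\Mbar}=\HSP{\Mbar}\), and \(\Phi\) is not a basis.
\end{proof}

\end{document}
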